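\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Unconditional correlations of zeta]{Correlations of the Riemann zeta function without the Riemann hypothesis}
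\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Curran proved, on the Riemann hypothesis, that
\[
\int_T^{2T}\prod_{k=1}^m|\zeta(\tfrac12+i(t+\alpha_k))|^{2\beta_k}dt\ll T(\log T)^{\sum\beta_k^2}\prod_{j<k}|\zeta(1+i(\alpha_j-\alpha_k)+1/\log T)|^{2\beta_j\beta_k}.
\]
We prove this unconditionally, for any number of factors and any exponents $0\le\beta_k<2$, for all shifts in $[-T/2,T/2]^m$ outside a set of measure $O(T^{m-\delta})$. Here $\delta>0$ depends only on $\max\beta_k$, and any $\delta<1$ is admissible if $\max\beta_k\le1$. The shifts may also be grouped into clusters, inside which they are arbitrary. The proof combines the method of Heap, Radziwi\l\l, and Soundararajan with the effective equidistribution theorem of Lindenstrauss, Mohammadi, and Wang.
\end{abstract}

\maketitle

\section{Introduction}

For exponents $\bb=(\beta_1,\dots,\beta_m)$ with $\beta_k\ge0$ and shifts $\ba=(\alpha_1,\dots,\alpha_m)$ with $|\alpha_k|\le T/2$, we study
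\[
M_{\ba,\bb}(T)=\int_T^{2T}\prod_{k=1}^m|\zeta(\tfrac12+i(t+\alpha_k))|^{2\beta_k}\,dt.
\]
On the Riemann hypothesis, Chandee \cite{Chandee} bounded these moments to within $(\log T)^\ve$ for small shifts, and Ng, Shen, and Wong \cite{NSW} removed this loss for two equal exponents. Building on Harper \cite{Harper}, Curran \cite{Curran} then showed that the Riemann hypothesis implies
\begin{equation}\label{eq:main}
M_{\ba,\bb}(T)\ll T(\log T)^{\beta_1^2+\dots+\beta_m^2}\prod_{1\le j<k\le m}|\zeta(1+i(\alpha_j-\alpha_k)+1/\log T)|^{2\beta_j\beta_k}
\end{equation}
for each $\bb$, uniformly in $\ba$. He obtained the matching conditional lower bound in \cite{CurranLB}. Durkan, Karak, and Mahatab \cite{DKM} have extended both results to Dedekind zeta functions on the generalized Riemann hypothesis.

The sharp unconditional results that we know of in the literature stop when the total degree $2(\beta_1+\dots+\beta_m)$ reaches four. Bettin \cite{Bettin} and Kovaleva \cite{Kovaleva} evaluated second and fourth moments with large shifts. Heap, Radziwi\l\l, and Soundararajan \cite{HRS} proved \eqref{eq:main} for $m=1$ and $\beta_1\le2$, and Curran \cite{CurranMoM} treated $\bb=(\beta,\beta)$ with $\beta\le1$ and shifts up to $T^{1/2-\ve}$. Hagen \cite{Hagen} recently gave sharp upper bounds for unshifted products of $L$-functions of total degree at most four. Beyond the fourth moment, every known bound for $\ba=\boldsymbol0$ loses a power of $T$; see de Faveri and Pandey \cite{dFP}. We show that, once a thin set of shifts is discarded, \eqref{eq:main} holds unconditionally with no limit on the total degree.

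\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $m\ge1$, and let $0\le\beta_k\le\beta_0<2$ for $k=1,\dots,m$. Then \eqref{eq:main} holds for all $\ba\in[-T/2,T/2]^m$ outside a set of measure
\[
O\big(T^{m-c(2-\beta_0)}\big).
\]
If $\beta_0\le1$, then for any fixed $\delta<1$ it holds outside a set of measure $O(T^{m-\delta})$.
\end{theorem}

\begin{rmk}
Implied constants may depend on $m$, $\beta_0$, and $\delta$, but never on $\ba$. We always take $T$ large in terms of these parameters.
\end{rmk}

For typical $\ba$ the shifts are far apart. The next theorem also allows groups of nearby shifts, for which the zeta factors in \eqref{eq:main} are as large as powers of $\log T$. Given a partition of $\{1,\dots,m\}$ into nonempty sets $I_1,\dots,I_r$, put $\beta(I_j)=\sum_{k\in I_j}\beta_k$. By a \emph{transversal} of $\ba$ we mean a vector $(\alpha_{k_1},\dots,\alpha_{k_r})$ with $k_j\in I_j$.

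\begin{theorem}\label{thm:cluster}
Let $r\ge1$, $0\le\beta_0<2$, and $0<\delta<1$. There are sets $\mathcal E,\mathcal E'\subset[-T/2,T/2]^r$, depending only on $T,r,\beta_0,\delta$, with
\[
\meas\mathcal E\ll T^{r-c(2-\beta_0)},\qquad\meas\mathcal E'\ll T^{r-\delta},\qquad\mathcal E=\emptyset\ \text{ if }r=1,
\]
such that \eqref{eq:main} holds in each of the following cases.
\begin{enumerate}
\item[(a)] $\beta(I_1)\le2$, $\beta(I_j)\le\beta_0$ for $2\le j\le r$, and no transversal of $\ba$ lies in $\mathcal E$.
\item[(b)] $\beta(I_j)\le1$ for all $j$, and no transversal of $\ba$ lies in $\mathcal E'$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} is the case where each $I_j$ has one element. The case $r=1$ gives \eqref{eq:main} for all shifts in total degree at most four; this much is a direct adaptation of \cite{HRS}.

For comparison, \cite{HRS} and Fubini's theorem give $M_{\ba,\bb}(T)\le\lambda T(\log T)^{\sum\beta_k^2}$ for all but a proportion $O(1/\lambda)$ of the shifts. That argument does not see the zeta factors in \eqref{eq:main}, and it saves a power of $T$ in the exceptional set only by losing the same power in the bound.

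Our theorems do not contain Curran's, since we exclude some shifts and restrict the individual exponents. Removing the exceptional set for all $m$ would prove the Lindel\"of hypothesis. Allowing $\beta_1>2$, even for all but $o(T^m)$ of the shifts, would bound the $2\beta_1$-th moment of zeta by $T(\log T)^{O(1)}$, because Selberg's central limit theorem shows that the other factors are almost always at least $(\log T)^{-O(1)}$. We have not computed the constant $c$.

The proof starts as in \cite{RS,HRS}, by bounding each cluster by a fourth power of zeta times a short Dirichlet polynomial. This leaves a product of $r$ fourth powers, whose mean we cannot evaluate. We replace these one at a time by trigonometric polynomials. The error is small for most shifts, provided the difference has a uniformly small Fourier transform. This use of a Fourier uniform majorant is borrowed from additive number theory, as in Green \cite{Green}.

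The main work is therefore to understand $\int|\zeta(\frac12+it)|^4e^{-i\xi t}dt$ for \emph{every} real $\xi$. When $e^\xi$ is close to a rational of small height, the formula of Hughes and Young \cite{HY} applies. Otherwise we use the classical link between the Fourier transform of $|\zeta|^2$ and Eisenstein series (see \cite{BC}) to obtain an integral along a curve in a product of two spaces of lattices. We equidistribute this curve with the theorem of Lindenstrauss, Mohammadi, and Wang \cite{LMW}. That part of the argument is modelled on work on quadratic forms of signature $(2,2)$ \cite{EMM1,EMM2,LMWtorus}, and uses the linearization method of Dani and Margulis \cite{DM}.

\section{Notation and preliminary tools}

Write $Z(t)=|\zeta(\frac12+it)|$, $e(x)=e^{2\pi ix}$, and $\wh g(\xi)=\int g(t)e^{-i\xi t}dt$. The letters $\ve$ and $A$ denote arbitrarily small and arbitrarily large positive constants. Put
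\[
Q=T^{1/100}.
\]
Fix a smooth function $0\le w\le1$, supported in $[2/5,3]$ and equal to $1$ on $[1/2,5/2]$, and set
\[
g(t)=Z(t)^2w(t/T),\qquad f(t)=g(t)^2 .
\]
We use freely that $\int f\ll T(\log T)^4$. Since $\sum_{p\le T}p^{-1}\cos(\alpha\log p)=\log|\zeta(1+i\alpha+1/\log T)|+O(1)$ for all real $\alpha$ (see \cite[Section 2]{Curran}), the right side of \eqref{eq:main} is $\asymp T\fS$, where
\[
\fS=\exp\Big(\sum_{p\le T}\frac1p\Big|\sum_{k\le m}\beta_kp^{-i\alpha_k}\Big|^2\Big)\ge1 .
\]

Let
\[
V(x)=\frac1{2\pi i}\int_{(2)}(1-4s^2)e^{s^2}x^{-s}\frac{ds}s .
\]
This function is smooth on $[0,\infty)$, it decays rapidly together with its derivatives, and $V(x)=1+O(x^A)$. The following approximate functional equation is \cite[Lemma 1]{BCR}.

\begin{lemma}\label{lem:AFE}
For $t\asymp T$,
\[
Z(t)^2=2\sum_{m,n\ge1}\frac{(m/n)^{-it}}{\sqrt{mn}}V\Big(\frac{2\pi mn}t\Big)+O(T^{-2/3}).
\]
\end{lemma}

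For $z\in\mathbb C^4$ put $\sigma_{z_1,z_2}(n)=\sum_{n_1n_2=n}n_1^{-z_1}n_2^{-z_2}$ and
\[
A_z=\frac{\prod_{j\in\{1,2\}}\prod_{k\in\{3,4\}}\zeta(1+z_j+z_k)}{\zeta(2+z_1+z_2+z_3+z_4)},\qquad
B_z(p^l)=\frac{\sum_{j\ge0}\sigma_{z_1,z_2}(p^{j+l})\sigma_{z_3,z_4}(p^j)p^{-j}}{\sum_{j\ge0}\sigma_{z_1,z_2}(p^{j})\sigma_{z_3,z_4}(p^j)p^{-j}} .
\]
Extend $B_z$ multiplicatively, and let $B_z^*=B_{(z_3,z_4,z_1,z_2)}$. We need the following case of \cite[Theorem 1.1]{HY}.

\begin{lemma}\label{lem:HY}
Let $W\ge0$ be smooth and supported in $[2T/5,3T]$, with $W^{(j)}\ll_j(Q/T)^j$. Let $(a,b)=1$, $ab\le Q$, and $z_j\ll1/\log T$. Then
\begin{multline*}
\int\Big(\frac ab\Big)^{it}\zeta(\tfrac12+z_1+it)\zeta(\tfrac12+z_2+it)\zeta(\tfrac12+z_3-it)\zeta(\tfrac12+z_4-it)W(t)\,dt\\
=\sum_{z'}\frac{A_{z'}B_{z'}(a)B^*_{z'}(b)}{\sqrt{ab}}\int\Big(\frac t{2\pi}\Big)^{\frac12\sum_j(z_j'-z_j)}W(t)\,dt+O(T^{4/5}).
\end{multline*}
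Here $z'$ runs over $z$, $(-z_3,-z_4,-z_1,-z_2)$, and the four vectors obtained from $z$ by replacing one pair $(z_j,z_k)$, with $j\le2<k$, by $(-z_k,-z_j)$.
\end{lemma}

Let $\X=\SL_2(\R)/\SL_2(\Z)$ be the space of unimodular lattices in $\R^2$, with its invariant probability measure. The \emph{height} $\hgt(\Lambda)$ is the reciprocal of the length of a shortest nonzero vector of $\Lambda$. The set $\{\hgt>Y\}$ has measure $O(Y^{-2})$. We let $\SL_2(\R)$ act diagonally on $\X^2$. Distances and volumes come from a right invariant Riemannian metric on $\SL_2(\R)^2$, and derivatives are Lie derivatives for the left action. Put
\[
\mathsf a(x)=\begin{pmatrix}x^{1/2}&0\\0&x^{-1/2}\end{pmatrix},\qquad\mathsf n(r)=\begin{pmatrix}1&r\\0&1\end{pmatrix}.
\]
Our deepest tool is \cite[Theorem 1.1]{LMW} for the lattice $\SL_2(\Z)^2$, with starting points in a compact set.

\begin{lemma}\label{lem:LMW}
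There are absolute constants $A_0\ge1$, $\kappa_0>0$ and a Sobolev norm $\mathcal S$ with the following property. Let $\mathcal K\subset\X^2$ be compact, $x\in\mathcal K$, $R\ge R_0(\mathcal K)$, and $\ell\ge R^{A_0}$. Then either
\[
\int_0^1\varphi(\mathsf a(\ell)\mathsf n(r)x)\,dr=\int_{\X^2}\varphi+O(\mathcal S(\varphi)R^{-\kappa_0})\qquad\text{for all }\varphi\in C_c^\infty(\X^2),
\]
or $x$ lies within $R^{A_0}(\log\ell)^{A_0}/\ell$ of a periodic $\SL_2(\R)$-orbit of volume at most $R$.
\end{lemma}

Finally, let $X(p)$ be independent random variables, uniform on the unit circle, and extend $X$ to a homomorphism on the positive rationals. Put $X_\alpha(q)=X(q)q^{-i\alpha}$. To a finite sum $F(t)=\sum_qc(q)q^{-it}$ we attach $F(X)=\sum_qc(q)X(q)$, so that $F(t+\alpha)$ corresponds to $F(X_\alpha)$.

Let $\nu$ be a bounded real number and $Y\ge1$. We say that nonnegative functions $\omega_p$ on the unit circle, indexed by $p\le T$, have \emph{type} $(\nu,Y)$ if
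\begin{equation}\label{eq:type}
\omega_p(x)=1+\frac{2\Re(\lambda_px)}{\sqrt p}+\frac{\rho_p+\Re(\sigma_px^2)}p+O(p^{-3/2}),
\end{equation}
where $\sigma_p\ll1$ and both $\lambda_p-\nu$ and $\rho_p-\nu^2$ are $O(\min(1,Y\log p/\log T))$. For example, $\exp(2\nu\Re x/\sqrt p)$ has type $(\nu,1)$.

\begin{defn}
A finite sum $\Omega(t)=\sum_qc(q)q^{-it}$ is a \emph{model of order $\nu$ and length $M\le T$} if the following hold.
\begin{enumerate}
\item[(M1)] For $(a,b)=1$ we have $c(a/b)\ll T^\ve(ab)^{-1/2}$, and $c(a/b)=0$ unless $a,b\le M$.
\item[(M2)] There is a measure $\mu$ on a space of parameters such that
\[
0\le\Omega(X)\ll\int\prod_{p\le T}\omega_p(X(p))\,d\mu .
\]
Here $\omega_p$ and $Y$ depend on the parameter, $\omega_p$ has type $(\nu,Y)$ uniformly, and $\int Y^Ad\mu\ll_A1$.
\end{enumerate}
\end{defn}

Section \ref{sec:minor} bounds $\wh f$ on the minor arcs. In Section \ref{sec:models} we construct models of orders $1$ and $4$, and in Section \ref{sec:generic} we substitute them for zeta at generic shifts. Section \ref{sec:torus} bounds the resulting expectations and proves Theorem \ref{thm:cluster}.

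\section{The fourth moment on the minor arcs}\label{sec:minor}

Call $\xi\in\R$ \emph{minor} if $|\xi-\log(a/b)|>Q/T$ for all positive integers $a,b$ with $ab\le Q$. In this section $m$ and $r$ are free variables, and $\vartheta=1/1000$.

\begin{prop}\label{prop:minor}
There is an absolute $\kappa_1>0$ such that $\wh f(\xi)\ll T^{1-\kappa_1}$ for all minor $\xi$.
\end{prop}

We begin with two formulas for $\wh g$. Put
\[
\Psi(x,y)=\int w(\tau)V(2\pi x/\tau)e^{-iy\tau}d\tau\qquad(x\ge0,\ y\in\R).
\]
All derivatives of $\Psi$ decay rapidly in both variables. For $v=(v_1,v_2)\ne0$ and $\Lambda\in\X$, define
\[
\Phi(v)=\begin{cases}v_2^{-1}\Psi(v_2^2,v_1/v_2)&v_2>0,\\0&v_2\le0,\end{cases}\qquad\qquad\Theta(\Lambda)=\sum_{0\ne v\in\Lambda}\Phi(v).
\]
Then $\Phi$ is smooth on $\R^2\setminus\{0\}$, and its derivatives of order $j$ are $\ll_j|v|^{-1-j}(1+|v|)^{-A}$. A lattice of height $h$ has $O(\rho h+\rho^2)$ nonzero vectors of length at most $\rho$, and none if $\rho<1/h$. Hence $\Theta$ is smooth, and $\Theta$ and each of its derivatives are
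\begin{equation}\label{eq:growth}
\ll\hgt(\Lambda)\log(2+\hgt(\Lambda)).
\end{equation}
Since $w$ vanishes near $0$, Fourier inversion gives $\int\Psi(x,y)\,dy=0$. Siegel's mean value formula therefore gives
\begin{equation}\label{eq:meanzero}
\int_\X\Theta=\int_{\R^2}\Phi=0.
\end{equation}

For $T'>0$ put
\[
G_{T'}(u)=\mathsf a(T')\,\mathsf k\,\mathsf a(e^u),\qquad\mathsf k=\begin{pmatrix}1&-1\\1/2&1/2\end{pmatrix},\qquad\Lambda_{T'}(u)=G_{T'}(u)\Z^2 .
\]
The vector of $\Lambda_{T'}(u)$ coming from $(m,n)\in\Z^2$ is
\begin{equation}\label{eq:vec}
v=\Big(\sqrt{T'}(me^{u/2}-ne^{-u/2}),\ \frac{me^{u/2}+ne^{-u/2}}{2\sqrt{T'}}\Big).
\end{equation}
When $m,n\ge1$ this is
\begin{equation}\label{eq:vec2}
v=\big(2\sqrt{mnT'}\sinh(\theta/2),\ \sqrt{mn/T'}\cosh(\theta/2)\big),\qquad\theta=u+\log(m/n).
\end{equation}

\begin{lemma}\label{lem:ghat}
We have $\int_{|u|>2\log T}|\wh g(u)|^2du\ll1$. For $|u|\le\log T$,
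\begin{equation}\label{eq:lattice}
\wh g(u)=2\sqrt T\,\Theta(\Lambda_T(u))+O(T^{1/3}).
\end{equation}
For $u\ge-\log T$,
\begin{equation}\label{eq:fourier}
\wh g(u)=2\pi e^{u/2}\sum_{n\ge1}d(n)e(-ne^u)w(2\pi ne^u/T)+O\big((1+e^{-u/2})\log T\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $g_0$ be $w(t/T)$ times the main term of Lemma \ref{lem:AFE}. Then $\|g-g_0\|_1\ll T^{1/3}$, $\|g-g_0\|_2\ll1$, and
\begin{equation}\label{eq:g0}
\wh g_0(u)=2T\sum_{m,n\ge1}(mn)^{-1/2}\Psi(mn/T,T\theta).
\end{equation}
If $|u|>2\log T$, every term has $|\theta|\ge|u|/4$ or $mn\ge Te^{|u|/4}$, so $\wh g_0(u)\ll u^{-2}$. Plancherel's theorem gives the first claim.

By \eqref{eq:vec2}, a pair $m,n\ge1$ contributes to $2\sqrt T\,\Theta(\Lambda_T(u))$ the amount
\[
\frac{2T}{\sqrt{mn}\cosh(\theta/2)}\Psi\Big(\frac{mn}T\cosh^2(\theta/2),\,2T\tanh(\theta/2)\Big).
\]
This differs from the corresponding term of \eqref{eq:g0} by $O(T^{-7/10}(mn)^{-1/2}(1+mn/T)^{-A})$. Indeed, both terms are negligible if $|\theta|>T^{-9/10}$, and otherwise we apply the mean value theorem. These differences sum to $O(1)$. The remaining vectors with $v_2>0$ have $mn\le0$, hence $|v_1|\ge2Tv_2$ and $\Phi(v)\ll T^{-A}|v|^{-1}(1+|v|)^{-3}$. They are negligible because $\hgt(\Lambda_T(u))\ll T$. This proves \eqref{eq:lattice}.

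For \eqref{eq:fourier}, write $Z(t)^2=\chi(\frac12-it)\zeta(\frac12+it)^2$, where $\zeta(s)=\chi(s)\zeta(1-s)$. Moving the contour in $V$ to the left gives
\[
\zeta(\tfrac12+it)^2=\sum_nd(n)n^{-1/2-it}V(n/T^3)+O(T^{-A})\qquad(t\asymp T).
\]
By Stirling's expansion, $\chi(\frac12-it)$ is $\exp(it\log(t/2\pi e)-i\pi/4)$ times $1+O(1/t)$, and the expansion may be differentiated. Stationary phase at $t=2\pi x$ gives
\[
\int\chi(\tfrac12-it)x^{-it}w(t/T)\,dt=2\pi\sqrt x\,e(-x)w(2\pi x/T)+O(T^{-1/2}),
\]
and the integral is $O(T^{-A})$ unless $x\asymp T$. Take $x=ne^u$ and sum over $n$. The relevant $n$ are $\ll Te^{-u}\le T^2$, so $V(n/T^3)$ may be replaced by $1$.
\end{proof}

Fix a minor $\xi$. Since $g$ is real, $2\pi\wh f(\xi)=\int\wh g(u)\overline{\wh g(u-\xi)}\,du$. Also $\|\wh g\|_2\ll T^{1/2+\ve}$. By Lemma \ref{lem:ghat} and the Cauchy--Schwarz inequality, the $u$ with $\max(|u|,|u-\xi|)>2\log T$ contribute $O(T^{1/2+\ve})$, even in absolute value. It therefore suffices to save a fixed power of $T$ in
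\[
C(I)=\int_I\wh g(u)\overline{\wh g(u-\xi)}\,du,\qquad I=[u_1-\tfrac12,u_1+\tfrac12],
\]
when $u_1$ and $u_2=u_1-\xi$ are $O(\log T)$. The substitutions $(u,\xi)\mapsto(-u,-\xi)$ and $(u,\xi)\mapsto(u-\xi,-\xi)$ conjugate the integrand, and $-\xi$ is minor. So we may assume that $u_1\ge|u_2|$.

\begin{lemma}\label{lem:edge}
If $u_1>(1-\vartheta)\log T$, then $C(I)\ll T^{1-\vartheta+\ve}$.
\end{lemma}

\begin{proof}
Put $N_1=Te^{-u_1}<T^\vartheta$. Suppose first that $u_2\ge-(1-3\vartheta)\log T$, and put $N_2=Te^{-u_2}\le T^{2-3\vartheta}$. Insert \eqref{eq:fourier} for both factors. The error terms contribute $O(T^{1-\vartheta})$ by the Cauchy--Schwarz inequality. The main terms oscillate like $e(-(n_1-n_2e^{-\xi})e^u)$, so by the first derivative test they contribute
\[
\ll\frac{T^{1+\ve}}{\sqrt{N_1N_2}}\sum_{n_1\asymp N_1}\sum_{n_2\asymp N_2}\min\Big(1,\frac1{T|\xi-\log(n_2/n_1)|}\Big).
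\]
The inner sum is $\ll1+N_2T^{-1}\log T$. The total is thus $\ll T^{1+\ve}(\sqrt{N_1/N_2}+\sqrt{N_1N_2}/T)$, which suffices if $N_2\ge T^{3\vartheta}$. If $N_2<T^{3\vartheta}$, then $n_1n_2\le Q$. As $\xi$ is minor, each minimum is at most $1/Q$, and the total is $\ll T^{1+2\vartheta+\ve}/Q$.

Now suppose that $u_2<-(1-3\vartheta)\log T$, and put $N_2=Te^{u_2}<T^{3\vartheta}$. Apply \eqref{eq:fourier} to $\wh g(u)$ and to $\wh g(\xi-u)=\overline{\wh g(u-\xi)}$. The phase $n_1e^u+n_2e^{\xi-u}$ has second derivative $\asymp T$, so the main terms contribute $\ll T^{1/2+\ve}\sqrt{N_1N_2}$.
\end{proof}

For the rest of the section we may assume that
\begin{equation}\label{eq:bulk}
|u|,\ |u-\xi|\le\log(T/\ell)+1\quad\text{on }I,\qquad\text{where }\ell=T^\vartheta.
\end{equation}
By \eqref{eq:lattice},
\begin{equation}\label{eq:CI}
C(I)=4T\int_I\Theta(\Lambda_T(u))\overline{\Theta(\Lambda_T(u-\xi))}\,du+O(T^{5/6+\ve}).
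\end{equation}
We study the curves
\[
x_{T'}(u)=(\Lambda_{T'}(u),\Lambda_{T'}(u-\xi))\in\X^2,\qquad T/\ell\le T'\le T.
\]
The next two lemmas show that they spend little time in the cusp or near periodic orbits.

\begin{lemma}\label{lem:cusp}
Let $Y\ge1$. The set of $u\in I$ for which some component of $x_{T'}(u)$ has height greater than $Y$ has measure $\ll Y^{-2}\log T$. The set for which both components of $x_T(u)$ do has measure
\[
\ll T^\ve Y^{-2}(Y^{-2}+Q^{-1/2}).
\]
\end{lemma}

\begin{proof}
We may take $Y\ge2$. By \eqref{eq:vec} and \eqref{eq:bulk}, a nonzero vector with $mn\le0$ has length greater than $1/2$. So if $\hgt(\Lambda_{T'}(u))>Y$, then \eqref{eq:vec2} provides $m,n\ge1$ with
\begin{equation}\label{eq:short}
mn\le T'/Y^2,\qquad|u+\log(m/n)|\le1/(Y\sqrt{mnT'}).
\end{equation}
The same applies with $u-\xi$ in place of $u$. Summing the lengths of these intervals gives the first claim.

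For the second, let $(m,n)$ and $(m',n')$ be the pairs attached to $u$ and $u-\xi$. Restrict to dyadic ranges $M\le mn<2M$ and $M'\le m'n'<2M'$, with $M,M'\le T/Y^2$. Let $\Delta$ be the larger and $\Delta'$ the smaller of $1/(Y\sqrt{MT})$ and $1/(Y\sqrt{M'T})$. Then
\[
\sqrt{MM'}\,\Delta\Delta'=1/(Y^2T),\qquad1/T\le\Delta\le1.
\]
The integers $a=nm'$ and $b=mn'$ satisfy $ab\le4MM'$ and $|\xi-\log(a/b)|\le2\Delta$. By the divisor bound, each such pair $(a,b)$ accounts for a set of $u$ of measure $\ll T^\ve\Delta'$.

These pairs lie in a triangle of area $O(MM'\Delta)$ with a vertex at the origin. If they are not on one line through the origin, Pick's theorem shows that there are $O(MM'\Delta)$ of them. They then contribute $\ll T^\ve MM'\Delta\Delta'\le T^\ve Y^{-4}$. Otherwise they are multiples of one coprime pair $(a_0,b_0)$, and they contribute
\[
\ll T^\ve\Delta'\sqrt{\frac{MM'}{a_0b_0}}=\frac{T^\ve}{Y^2\,T\Delta\sqrt{a_0b_0}} .
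\]
As $\xi$ is minor, either $a_0b_0>Q$ or $2T\Delta>Q$. This proves the claim.
\end{proof}

\begin{lemma}\label{lem:periodic}
Let $R\le\ell$ be sufficiently large. The set of $u\in I$ for which $x_{T'}(u)$ lies within $R^{-7}$ of a periodic orbit of volume at most $R$ has measure $\ll R^{-1}\log T$.
\end{lemma}

\begin{proof}
If $(g_1\Z^2,g_2\Z^2)$ has a periodic orbit, then $g_1^{-1}g_2$ commensurates $\SL_2(\Z)$. It thus equals $D^{-1/2}\gamma$ for a primitive integer matrix $\gamma$ of determinant $D\ge1$. The stabilizer is conjugate to $\Gamma_0(D)$, so the orbit has volume $\gg D$. Hence for each $u$ in question there is an integer matrix $\gamma=(\gamma_{jk})$, of determinant $1\le D\ll R$, with
\begin{equation}\label{eq:close}
\|h_\gamma(u)-1\|\ll R^{-7},\qquad h_\gamma(u)=D^{-1/2}G_{T'}(u)\,\gamma\,G_{T'}(u-\xi)^{-1}.
\end{equation}
Here $\|\cdot\|$ is the Euclidean norm. We show that for each fixed $D$ these $u$ have measure $\ll R^{-2}\log T$. Note that $h_\gamma(u)=\mathsf a(T')\,\mathsf kM\mathsf k^{-1}\mathsf a(T')^{-1}$, where
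\[
M=D^{-1/2}\begin{pmatrix}\gamma_{11}e^{\xi/2}&\gamma_{12}e^{u-\xi/2}\\\gamma_{21}e^{\xi/2-u}&\gamma_{22}e^{-\xi/2}\end{pmatrix}.
\]

We first claim that no $\gamma$ has $\|h_\gamma(u)-1\|<1$ throughout $I$. The upper right entry of $h_\gamma(u)$ is $T'(M_{11}-M_{22}+M_{12}-M_{21})$. If it is bounded by $1$ on $I$, then the linear independence of $1$ and $e^{\pm(u-u_1)}$ shows that $M_{11}-M_{22}$, $M_{12}$, and $M_{21}$ are all $O(1/T')$. Then $\gamma_{12}\gamma_{21}\ll D/T'^2$, so this integer is $0$. It follows that $\gamma_{11}\gamma_{22}=D$ and $M_{11}M_{22}=1$, whence
\[
e^\xi\gamma_{11}/\gamma_{22}=M_{11}^2=1+O(\ell/T).
\]
Since $D\ll\ell=Q^{1/10}$, this is impossible for minor $\xi$.

Let $J$ be a connected component of $\{u\in I:\|h_\gamma(u)-1\|<R^{-3}\}$. By the claim, the norm equals $R^{-3}$ at an endpoint of $J$. Now $e^{2u}\|h_\gamma(u)-1\|^2$ is a polynomial in $e^u$ of degree at most four. By Remez's inequality, \eqref{eq:close} holds on a subset of $J$ of measure $\ll(R^{-8})^{1/4}|J|=R^{-2}|J|$.

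It remains to sum over $\gamma$ and $J$. Let $\mathcal C$ be the set of $u\in I$ where some component of $x_{T'}(u)$ has height greater than $R$. By Lemma \ref{lem:cusp}, $\meas\mathcal C\ll R^{-2}\log T$. Suppose that $u\notin\mathcal C$ and $\gamma\ne\gamma'$. Then $\sqrt D(h_\gamma(u)-h_{\gamma'}(u))$ is a nonzero linear map taking $\Lambda_{T'}(u-\xi)$ into $\Lambda_{T'}(u)$. The first lattice has a basis of vectors of length $O(R)$, and nonzero vectors of the second have length at least $1/R$. Hence $\|h_\gamma(u)-h_{\gamma'}(u)\|\gg R^{-5/2}$, and $u$ lies in at most one of the intervals $J$.

The intervals with $\meas(J\cap\mathcal C)\le|J|/2$ therefore have total length at most $2$, and they contribute $O(R^{-2})$. The union of the other intervals has measure at most $4\meas\mathcal C$, as one sees by passing to a subcover of multiplicity at most two.
\end{proof}

\begin{lemma}\label{lem:equi}
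There are absolute constants $A_1,\kappa_2>0$ with the following property. Let $Y\ge2$, and let $\varphi\in C^\infty(\X^2)$ be supported where both heights are at most $2Y$. Suppose that $\varphi$ and each of its derivatives are $O(Y^3)$. Then
\[
\int_I\varphi(x_T(u))\,du=\int_{\X^2}\varphi+O(Y^{A_1}T^{-\kappa_2}).
\]
\end{lemma}

\begin{proof}
From \eqref{eq:vec},
\[
G_{T'}(u+s)=\begin{pmatrix}\cosh(s/2)&2T'\sinh(s/2)\\\sinh(s/2)/(2T')&\cosh(s/2)\end{pmatrix}G_{T'}(u).
\]
For $0\le s\le\ell/T$ the matrix here is $(1+O(\ell^3/T^2))\,\mathsf n(T's)$, and so
\begin{equation}\label{eq:flow}
\dist\big(x_{T'}(u+s),\,\mathsf n(T's)x_{T'}(u)\big)\ll1/T.
\end{equation}
Put $F_\ell(x)=\int_0^1\varphi(\mathsf a(\ell)\mathsf n(r)x)\,dr$. Translating $u$ by $\ell r/T$ and averaging over $r\in[0,1]$ gives
\begin{equation}\label{eq:avg}
\int_I\varphi(x_T(u))\,du=\int_IF_\ell(x_{T/\ell}(u))\,du+O(Y^3\ell/T).
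\end{equation}

We next move the starting point into a fixed compact set, using a height function as in \cite{EMM1}. For a large integer $L$ and $v\ne0$ we have $\mathsf n(r)\mathsf a(L)v=L^{-1/2}(Lv_1+rv_2,v_2)$. For $0\le r<L$ this has length $\gg L^{1/2}|v|$ if $|v_1|\ge2|v_2|$, and length $\asymp L^{-1/2}|v|(1+|r+Lv_1/v_2|)$ otherwise. In both cases
\[
\frac1L\sum_{r=0}^{L-1}|\mathsf n(r)\mathsf a(L)v|^{-1/2}\ll L^{-1/4}|v|^{-1/2}.
\]
The matrices $\mathsf n(r)\mathsf a(L)$ and their inverses have norm $O(L^{1/2})$. So if a lattice has height greater than $L$, its shortest vector remains shortest under each of them. Otherwise all its images have height $O(L^{3/2})$. Put $\psi(\Lambda,\Lambda')=\hgt(\Lambda)^{1/2}+\hgt(\Lambda')^{1/2}$, and fix a large absolute constant $L$. Then there is a fixed compact set $\mathcal K$ such that
\begin{equation}\label{eq:drift}
\frac1L\sum_{r=0}^{L-1}\psi(\mathsf n(r)\mathsf a(L)x)\le\tfrac14\psi(x)+O(1)\le\tfrac12\psi(x)\qquad(x\notin\mathcal K).
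\end{equation}

Start a random walk at $y_0=x_{T/\ell}(u)$, and put $y_j=\mathsf n(r_j)\mathsf a(L)y_{j-1}$ with independent uniform digits $r_j\in\{0,\dots,L-1\}$. Stop when the walk is in $\mathcal K$, or at time $j_0=\lfloor\log\ell/(2\log L)\rfloor$ at the latest. Splitting $[0,1]$ into $L$ equal parts gives
\[
F_\ell(x)=\frac1L\sum_{r=0}^{L-1}F_{\ell/L}(\mathsf n(r)\mathsf a(L)x).
\]
Hence $F_\ell(y_0)$ is the expected value of $F_{\ell/L^j}(y_j)$ at the stopping time $j$. By \eqref{eq:drift}, the walk stops outside $\mathcal K$ with probability $\ll2^{-j_0}\psi(y_0)$. By Lemma \ref{lem:cusp}, the integral of this over $I$ is $\ll2^{-j_0}\log T$.

If the walk stops in $\mathcal K$, apply Lemma \ref{lem:LMW} with length $\ell/L^j\ge\ell^{1/2}$ and $R=\ell^{1/(2A_0+20)}$. Since $\mathcal S(\varphi)\ll Y^{O(1)}$, we get
\[
F_{\ell/L^j}(y_j)=\int_{\X^2}\varphi+O(Y^{O(1)}R^{-\kappa_0}),
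\]
unless $y_j$ is within $R^{-8}$ of a periodic orbit of volume at most $R$. For fixed $j\le j_0$ and fixed digits, $y_j=\mathsf n(r)x_{T'}(u)$ with $T'=L^jT/\ell$ and a fixed $0\le r<L^j$. By \eqref{eq:flow}, this point is within $O(1/T)$ of $x_{T'}(u+r/T')$. So by Lemma \ref{lem:periodic}, the exception occurs for a set of $u$ of measure $\ll R^{-1}\log T+\ell/T$. We average over the digits and sum over $j$. Both $R$ and $2^{j_0}$ are at least fixed positive powers of $T$, so the lemma follows from \eqref{eq:avg}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minor}]
By Lemma \ref{lem:edge}, it remains to bound the integral in \eqref{eq:CI}. Take $Y=T^{\kappa_2/(2A_1)}$. Let $\Theta_Y$ be $\Theta$ times a fixed smooth function of $\hgt/Y$ that equals $1$ on $[0,1]$ and vanishes beyond $2$. Where $\hgt>1$ the shortest vector is unique up to sign, so $\hgt$ is smooth there, with derivatives $O(\hgt)$. By \eqref{eq:growth}, Lemma \ref{lem:equi} applies to $\varphi=\Theta_Y\otimes\overline{\Theta_Y}$. By \eqref{eq:growth} and \eqref{eq:meanzero}, $\int_\X\Theta_Y\ll Y^{-1}\log Y$. Thus
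\[
\int_I\varphi(x_T(u))\,du\ll Y^{-1}+T^{-\kappa_2/2}.
\]

The integrand of \eqref{eq:CI} differs from $\varphi(x_T(u))$ only where some height exceeds $Y$. Both heights are $O(T^{1/2})$ by \eqref{eq:short}. So we may consider $O((\log T)^2)$ dyadic ranges, in which the larger height is $\asymp Y_1\gg Y$ and the smaller is $\asymp Y_2$. On such a range the integrand is $\ll T^\ve Y_1Y_2$. If $Y_2\le Y^{1/2}$, the first bound of Lemma \ref{lem:cusp} gives a contribution $\ll T^\ve Y_2/Y_1\ll T^\ve Y^{-1/2}$. Otherwise we take the geometric mean of the first bound at $Y_1$ and the second at $Y_2$, which gives
\[
\ll T^\ve(Y_2^{-2}+Q^{-1/2})^{1/2}\ll T^\ve(Y^{-1/2}+Q^{-1/4}).
\]
Each of these terms saves a fixed power of $T$.
\end{proof}

\section{Models for the second and fourth powers}\label{sec:models}

\begin{prop}\label{prop:model4}
There are an absolute constant $0<\kappa\le1/1000$, a model $\Omega_4$ of order $4$ and length $Q^4$, and a decomposition $f=f^\sharp+f^\flat$ into continuous functions supported in $[2T/5,3T]$, such that
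\[
|f^\sharp(t)|\ll\Omega_4(t)^{1/2},\qquad\sup_{\xi\in\R}|\wh{f^\flat}(\xi)|\ll T^{1-\kappa}.
\]
\end{prop}

\begin{proof}
Average Lemma \ref{lem:HY} over the circles $|z_j|=3^j/\log T$. The left side is holomorphic, so its average is its value at $z=0$. On these circles each $A_{z'}$ is $O((\log T)^4)$. Renaming $z'$ as $z$, we obtain
\begin{equation}\label{eq:major}
\int Z(t)^4\Big(\frac ab\Big)^{it}W(t)\,dt=\iint\frac{B_z(a)B_z^*(b)}{\sqrt{ab}}\varrho(z,t)W(t)\,d\mu_0(z)\,dt+O(T^{4/5}).
\end{equation}
Here $\mu_0$ is a positive measure of mass $6$ supported where $|z_j|\le81/\log T$, and $t^j\partial_t^j\varrho\ll_j(\log T)^4$ for $t\asymp T$. Neither $\mu_0$ nor $\varrho$ depends on $a$, $b$, or $W$. For such $z$ and $p\le T$, the definition of $B_z$ gives
\begin{equation}\label{eq:B}
B_z(p)=2+O\Big(\frac{\log p}{\log T}+\frac1p\Big),\qquad B_z(p^l)\ll(l+1)p^{81l/\log T},
\end{equation}
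and likewise for $B_z^*$. In particular both are $O(T^\ve)$ on integers up to $T$.

Fix a smooth function $\phi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Define
\begin{gather*}
F_z(t)=\sum_{(a,b)=1}\phi\Big(\frac{\log ab}{\log Q}\Big)\frac{B_z(a)B_z^*(b)}{\sqrt{ab}}\Big(\frac ab\Big)^{-it},\\
f^\sharp(t)=w(t/T)^2\int\varrho(z,t)F_z(t)\,d\mu_0(z),\qquad\Omega_4(t)=(\log T)^8\int|F_z(t)|^2d\mu_0(z),
\end{gather*}
and put $f^\flat=f-f^\sharp$. The bound for $f^\sharp$ is the Cauchy--Schwarz inequality.

The pair $(a,b)$ contributes $O(T^{1+\ve}(ab)^{-1/2}(1+T|\xi+\log(a/b)|)^{-A})$ to $\wh{f^\sharp}(\xi)$. So the pairs with $|\xi+\log(a/b)|>Q/T$ contribute $O(1)$ in total. At most one other pair occurs, since the numbers $\log(a/b)$ are at least $Q^{-4}$ apart. Suppose that there is one and that it has $ab\le Q$. We apply \eqref{eq:major} with
\[
W(t)=w(t/T)^2e^{-i(\xi+\log(a/b))t},
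\]
which is a linear combination of three admissible nonnegative weights. This gives $\wh{f^\flat}(\xi)\ll T^{4/5}$. In every other case $\xi$ is minor and $\wh{f^\sharp}(\xi)\ll T^{1+\ve}Q^{-1/2}$, so Proposition \ref{prop:minor} gives the required bound.

We now check that $\Omega_4$ is a model. Its length is at most $Q^4$. Write $H(a/b)=ab$ for coprime $a,b$. The coefficient of $\Omega_4$ at $q=\prod p^{l_p}$ is
\[
\ll T^\ve\prod_{p\le T}\sum_{j\in\Z}p^{-(|j|+|j+l_p|)/2}=\frac{T^\ve}{\sqrt{H(q)}}\prod_{p\le T}\Big(|l_p|+1+\frac2{p-1}\Big),
\]
which gives (M1). Fourier inversion gives $F_z(X)=\frac1{2\pi}\int\wh\phi(y)\prod_{p\le T}E_p(X(p))\,dy$, where
\[
E_p(x)=1+\sum_{l\ge1}p^{-l/2+ily/\log Q}\big(B_z(p^l)x^l+B_z^*(p^l)\bar x^{\,l}\big).
\]
Put $Y=1+|y|$. By \eqref{eq:B},
\[
E_p(x)=1+\frac{b_1x+b_2\bar x}{\sqrt p}+\frac{b_3x^2+b_4\bar x^2}p+O(p^{-3/2}),
\]
with $b_1,b_2=2+O(\min(1,Y\log p/\log T))$ and $b_3,b_4\ll1$. Therefore $\omega_p=(1+8/p)|E_p|^2$ satisfies \eqref{eq:type} with $\lambda_p=b_1+\overline{b_2}$ and $\rho_p=8+|b_1|^2+|b_2|^2$. It thus has type $(4,Y)$. Since $(\log T)^8\asymp\prod_{p\le T}(1+8/p)$, the Cauchy--Schwarz inequality gives (M2) with $d\mu=|\wh\phi(y)|\,dy\,d\mu_0(z)$.
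\end{proof}

The second power is simpler, because it has a pointwise majorant.

\begin{prop}\label{prop:model1}
Fix $0<\eta\le1/10$. There is a model $\Omega_1$ of order $1$ and length $T^{1/2+2\eta}$ such that $Z(t)^2\ll\Omega_1(t)+T^{-1/3}$ for $T/2\le t\le5T/2$.
\end{prop}

\begin{proof}
Take a smooth probability density $\psi$ that is supported in $[\frac12-\eta,\frac12+\eta]$ and symmetric about $\frac12$. Choose $\phi\in C_c^\infty(\R)$ with $\phi(u)=\int_u^\infty\psi$ for $u\ge-1$, and put
\[
F_\tau(t)=\sum_n\phi\Big(\frac{\log n}{\log T}-\tau\Big)n^{-1/2-it},\qquad\Omega_1(t)=\int_{-\eta}^{\eta}\big(|F_\tau(t)|^2+|\partial_\tau F_\tau(t)|^2\big)\,d\tau .
\]
For $2\pi xy=t$ with $x,y\ge1$, the approximate functional equation \cite[Chapter IV]{Titchmarsh} reads
\[
\zeta(\tfrac12+it)=\sum_{n\le x}n^{-1/2-it}+\chi(\tfrac12+it)\sum_{n\le y}n^{-1/2+it}+O(x^{-1/2}+y^{-1/2}).
\]
Take $x=T^s$ and average against $\psi(s)\,ds$. This gives $Z(t)\le|F_0(t)|+|F_\tau(t)|+O(T^{-1/5})$ with $\tau=\log(t/2\pi T)/\log T$. Sobolev's inequality in $\tau$ yields the stated majorant.

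Property (M1) follows on expanding the squares. For (M2), apply Fourier inversion to $\phi$ and $\phi'$ as before. We may take $\omega_p(x)=|1-xp^{-1/2+iy/\log T}|^{-2}$, $Y=1+|y|$, and $d\mu=Y|\wh\phi(y)|\,dy$.
\end{proof}

\section{Moments over generic shifts}\label{sec:generic}

In this section $(\alpha_1,\dots,\alpha_n)$ is uniformly distributed in $[-T/2,T/2]^n$, and ``probability'' and ``mean'' refer to this distribution. The symbol $\E$ still refers to $X$. If $\cD(t)=\sum_{a\le N}c_aa^{-it}$ is a Dirichlet polynomial of length $N$, then
\begin{equation}\label{eq:l1}
|\cD(t)|^2=\sum_{a,b\le N}c_a\overline{c_b}\,(a/b)^{-it},\qquad\sum_{a,b\le N}|c_ac_b|\le N\,\E|\cD(X)|^2 .
\end{equation}
The exceptional sets below do not depend on the Dirichlet polynomials, which may therefore depend on the shifts.

\begin{lemma}\label{lem:diag}
Let $\Omega$ be a model of length $M$, let $n\ge0$, and let $1\le N\le T^{1/10}$. Outside a set of probability $\ll T^{-1+\ve}N^8(1+M^2/T)^n$, every Dirichlet polynomial $\cD$ of length $N$ satisfies
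\[
\frac1T\int_T^{2T}|\cD(t)|^2\prod_{k\le n}\Omega(t+\alpha_k)\,dt=\E\Big[|\cD(X)|^2\prod_{k\le n}\Omega(X_{\alpha_k})\Big]+O\big(N^{-1}\E|\cD(X)|^2\big).
\]
\end{lemma}

\begin{proof}
For $n=0$ this is the usual mean value theorem. In general, by \eqref{eq:l1}, it suffices to have $|R_q|\le TN^{-2}$ for all $q=a/b$ with $a,b\le N$, where
\[
R_q=\sum_{qq_1\cdots q_n\ne1}\ \prod_{k\le n}c(q_k)q_k^{-i\alpha_k}\int_T^{2T}(qq_1\cdots q_n)^{-it}dt .
\]
The frequencies $\log q_k$ are at least $M^{-2}$ apart. We apply the mean value theorem of Montgomery and Vaughan \cite{MV} in each variable $\alpha_k$. Write $q_k=a_k/b_k$ in lowest terms, and put $a'=aa_1\cdots a_n$ and $b'=bb_1\cdots b_n$. By (M1) and the divisor bound, the mean of $|R_q|^2$ is
\[
\ll T^\ve N^2\Big(1+\frac{M^2}T\Big)^n\sum_{\substack{a',b'\le T^{n+1}\\a'\ne b'}}\frac1{a'b'}\min\Big(T,\frac1{|\log(a'/b')|}\Big)^2 .
\]
Since $\sum_{h\ge1}\min(T,b'/h)^2\le2Tb'$, the last sum is $O(T\log T)$. Chebyshev's inequality and a union bound over $q$ finish the proof.
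\end{proof}

\begin{prop}\label{prop:transfer}
Let $N=T^{\kappa/10}$ and $n\ge0$. Let $\mathcal T$ be the set of $t\in[T,2T]$ with
\[
\prod_{2\le k\le n}\max(1,Z(t+\alpha_k))\le N .
\]
Outside a set of probability $O(1/N)$, which is empty if $n\le1$, all Dirichlet polynomials $\cN,\cN'$ of length $N^{1/2}$ satisfy
\begin{multline*}
\frac1T\int_{\mathcal T}|\cN(t)\cN'(t)|^2\prod_{k\le n}Z(t+\alpha_k)^4\,dt\\
\ll\E\Big[|\cN(X)|^4\prod_{k\le n}\Omega_4(X_{\alpha_k})\Big]+\E|\cN'(X)|^4+N^{-1}\E|\cN(X)|^4 .
\end{multline*}
\end{prop}

\begin{proof}
Put $\cD=\cN\cN'$. The case $n=0$ follows from the mean value theorem. Suppose that $n\ge2$. For $1\le j\le n$, let $\mathcal T_j$ be the set of $t\in[T,2T]$ with $\prod_{k>j}\max(1,Z(t+\alpha_k))\le N$. Thus $\mathcal T=\mathcal T_1\subset\dots\subset\mathcal T_n=[T,2T]$. Put
\[
G_j(t)=1_{\mathcal T_j}(t)\prod_{k<j}\Omega_4(t+\alpha_k)^{1/2}\prod_{k>j}Z(t+\alpha_k)^4 .
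\]
This function does not depend on $\alpha_j$, and
\[
G_j(t)^2\le N^4\prod_{k<j}\Omega_4(t+\alpha_k)\prod_{k>j}Z(t+\alpha_k)^4 .
\]
Termwise integration gives $\int_0^{3T}\Omega_4\ll T^{1+\ve}$. Together with the fourth moment bound, this shows that the mean of $\|G_j\|_2^2$ is $\ll N^4T^{1+\ve}$. By Plancherel's theorem and Proposition \ref{prop:model4}, for any $q>0$,
\[
\int_\R\Big|\int G_j(t)q^{-it}f^\flat(t+\alpha_j)\,dt\Big|^2d\alpha_j\ll T^{2-2\kappa}\|G_j\|_2^2 .
\]
The inner integral therefore has mean square $\ll N^4T^{2-2\kappa+\ve}$. Outside a set of probability $\ll N^{10}T^{-2\kappa+\ve}\ll1/N$, it is at most $TN^{-2}$ in absolute value for all $j$ and all $q=a/b$ with $a,b\le N$.

For these shifts, \eqref{eq:l1} and Proposition \ref{prop:model4} give
\[
\int G_j(t)Z(t+\alpha_j)^4|\cD(t)|^2dt\ll\int G_j(t)\Omega_4(t+\alpha_j)^{1/2}|\cD(t)|^2dt+\frac TN\E|\cD(X)|^2 ,
\]
because $Z(t+\alpha_j)^4=f(t+\alpha_j)$ on $[T,2T]$. For $j=1$ the left side is the integral to be estimated. For $j<n$ we have
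\[
G_j(t)\Omega_4(t+\alpha_j)^{1/2}\le G_{j+1}(t)Z(t+\alpha_{j+1})^4,
\]
so we may iterate. After $n$ steps we arrive at
\begin{equation}\label{eq:amgm}
\int_T^{2T}|\cD(t)|^2\prod_{k\le n}\Omega_4(t+\alpha_k)^{1/2}dt\le\int_T^{2T}\Big(|\cN(t)|^4\prod_{k\le n}\Omega_4(t+\alpha_k)+|\cN'(t)|^4\Big)dt .
\end{equation}
Now apply Lemma \ref{lem:diag} to $\cN^2$ and $\cN'^2$, and use $|\cD|^2\le|\cN|^4+|\cN'|^4$ in the error terms.

If $n=1$, we bound the integral by $\int_\R f(t+\alpha_1)|\cD(t)|^2dt$. For every $\alpha_1$, the part $f^\flat$ contributes $O(T^{1-\kappa}N\E|\cD(X)|^2)$. We treat $f^\sharp$ as in \eqref{eq:amgm}, over the range $0\le t+\alpha_1\le3T$. Here the off-diagonal sums $R_q$ are trivially $\ll T^\ve NQ^8\le TN^{-2}$, so no shift has to be excluded.
\end{proof}

\section{Moments of the models}\label{sec:torus}

We return to the setting of Theorem \ref{thm:cluster}. In case (a), put $\nu=4$ and $\eta=\kappa/10$. In case (b), put $\nu=1$ and $\eta=(1-\delta)/(4r+9)$, and use this $\eta$ in Proposition \ref{prop:model1}. In both cases let $N=T^\eta$.

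We split the primes into blocks, following \cite{Harper,Curran}. Put $T_0=1$ and, for $j\ge1$,
\[
c_j=\frac{e^j}{(\log\log T)^2},\qquad T_j=T^{c_j},\qquad K_j=c_j^{-3/4}.
\]
Let $J$ be the largest integer with $200mc_J^{1/4}\le\eta$. Then $K_{J+1}\asymp1$ and $\sum_{j\le J+1}e^{-K_j/2}\ll1$. By Mertens' estimate,
\begin{equation}\label{eq:mertens}
\sum_{T_{j-1}<p\le T}\frac1p\ll K_j^{2/3}\qquad(1\le j\le J+1).
\end{equation}
For $j\le J$ and $S\subset\{1,\dots,m\}$, define
\begin{gather*}
P_j(t)=\sum_{T_{j-1}<p\le T_j}p^{-1/2-it},\qquad P_j^*(t)=\max_{k\le m}|P_j(t+\alpha_k)|,\\
U_{j,S}(t)=\frac12\sum_{k\le m}(\beta_k-\nu1_{k\in S})P_j(t+\alpha_k),\qquad E_{j,S}(t)=\sum_{0\le n\le\lceil20mK_j\rceil}\frac{U_{j,S}(t)^n}{n!}.
\end{gather*}
Since $|U_{j,S}|\le2mP_j^*$, the Taylor series of the exponential gives
\begin{equation}\label{eq:taylor}
|E_{j,S}\,e^{-U_{j,S}}-1|\le e^{-K_j}\quad\text{if }P_j^*\le K_j,\qquad\quad|E_{j,S}|\le e^{2mP_j^*}\quad\text{always}.
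\end{equation}
The same definitions and bounds apply with $X$ in place of $t$. For $1\le v\le J+1$ and $1\le l\le m$, put
\[
\cN_{S,v,l}(t)=\Big(\frac{P_v(t+\alpha_l)}{K_v}\Big)^{\lceil K_v\rceil}\prod_{j<v}E_{j,S}(t),
\]
where the first factor is omitted if $v=J+1$. This Dirichlet polynomial has length at most $N^{1/2}$, because $21m\sum_{j\le J}c_jK_j\le100mc_J^{1/4}\le\eta/2$.

\begin{prop}\label{prop:torus}
Uniformly in $\ba$, $S$, $v$, and $l$, we have $\E|\cN_{S,v,l}(X)|^4\ll(\log T)^{O(1)}$ and
\[
\E\Big[|\cN_{S,v,l}(X)|^4\prod_{k\in S}\Omega_\nu(X_{\alpha_k})\Big]\ll e^{-K_v}\fS .
\]
\end{prop}

\begin{proof}
Apply (M2) for each $k\in S$, and fix the parameters. This gives functions $\omega_{p,k}$ of type $(\nu,Y)$, where $Y$ is the product of the individual values of $Y$. It suffices to prove the second bound with $\prod_{p\le T}\omega_{p,k}(X_{\alpha_k}(p))$ in place of $\Omega_\nu(X_{\alpha_k})$, allowing an extra factor $Y^{O(1)}$. The expectation now factors over the blocks of primes. Put
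\[
\Pi_j=\prod_{k\in S}\ \prod_{T_{j-1}<p\le T_j}\omega_{p,k}(X_{\alpha_k}(p)),\qquad\epsilon_p=\frac1p\min\Big(1,\frac{Y\log p}{\log T}\Big)+p^{-3/2}.
\]
Note that $\sum_{p\le T}\epsilon_p\ll1+\log Y$.

Multiplying out \eqref{eq:type} shows that boundedly many functions $\omega_p^{(h)}$ of types $(\nu_h,Y)$ satisfy, for any real $\theta_h$,
\[
\E\prod_h\omega_p^{(h)}(X_{\theta_h}(p))=1+\frac1p\Big|\sum_h\nu_hp^{-i\theta_h}\Big|^2+O(\epsilon_p).
\]
Now $|e^{U_{j,S}}|^4$ is a product of functions of types $(\beta_k-\nu1_{k\in S},1)$ at the shifts $\alpha_k$. The factors of $\Pi_j$ restore the missing $\nu1_{k\in S}$. Hence, for a suitable constant $C$,
\begin{equation}\label{eq:sharp}
\E\,\Pi_j|e^{U_{j,S}}|^4\le\fS_j:=\exp\Big(\sum_{T_{j-1}<p\le T_j}\Big(\frac1p\Big|\sum_{k\le m}\beta_kp^{-i\alpha_k}\Big|^2+C\epsilon_p\Big)\Big).
\end{equation}
For fixed $\lambda>0$ we also have $e^{\lambda P_j^*}\le\sum_{k\le m}\sum_{z^4=1}\exp(2\lambda\Re(zP_j(X_{\alpha_k})))$. After multiplication by $\Pi_j$, each term is a product over primes of factors with expectation $1+O(1/p)$. By \eqref{eq:mertens},
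\begin{equation}\label{eq:crude}
\E\,\Pi_je^{\lambda P_j^*}\le\exp(O(K_j^{2/3})).
\end{equation}

For $j<v$, \eqref{eq:taylor} gives
\[
|E_{j,S}|^4\le(1+e^{-K_j})^4|e^{U_{j,S}}|^4+\exp\big((8m+1)P_j^*-K_j\big).
\]
Since $\fS_j\ge1$, \eqref{eq:sharp} and \eqref{eq:crude} show that $\E\,\Pi_j|E_{j,S}|^4\le(1+O(e^{-K_j/2}))\fS_j$. The product of these bounds over $j<v$ is $\ll\fS Y^{O(1)}$.

If $v\le J$, the inequality $x\le e^{x-1}$ gives $(P_v^*/K_v)^{4\lceil K_v\rceil}\le\exp(8P_v^*-4K_v)$. Each prime above $T_v$ contributes a factor $1+O(1/p)$. By \eqref{eq:mertens} and \eqref{eq:crude}, the primes in $(T_{v-1},T]$ contribute in all
\[
\le\exp\big(-4K_v+O(K_v^{2/3})\big)\ll e^{-K_v}.
\]
If $v=J+1$ they contribute $O(1)$, which is again $O(e^{-K_v})$. This proves the second bound.

For the first bound, use $|\cN_{S,v,l}|^4\le\prod_{j\le J}e^{8mP_j^*}$ and \eqref{eq:crude} without the factor $\Pi_j$, and note that $\sum_{j\le J}K_j^{2/3}\ll\log\log T$.
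\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cluster}]
Given $t\in[T,2T]$, let $v$ be the least $j\le J$ with $P_j^*(t)>K_j$, and choose $l$ with $|P_v(t+\alpha_l)|>K_v$. If there is no such $j$, put $v=J+1$ and $l=1$. Write
\[
Z_k=Z(t+\alpha_k),\qquad e_k=\exp\Big(\sum_{j<v}\Re P_j(t+\alpha_k)\Big).
\]
By \eqref{eq:taylor} and the choice of $v$ and $l$, for every $S$,
\begin{equation}\label{eq:poly}
\prod_{k\le m}e_k^{\beta_k-\nu1_{k\in S}}\ll|\cN_{S,v,l}(t)|^2 .
\end{equation}
Below, $S$ runs over the sets that meet each $I_j$ at most once. We order the elements of $S$ by the index $j$, so that $(\alpha_k)_{k\in S}$ is a subvector of a transversal.

\emph{Case} (b). Let $\mathcal E'$ consist of the vectors that have a subvector in the exceptional set of Lemma \ref{lem:diag} for $\Omega_1$. Its measure is $\ll T^{r-1+(8+4r)\eta+\ve}\ll T^{r-\delta}$. We have $\beta(I_j)\le1$ and $e_k^{-1}\le\exp(\sum_{j\le J}K_j)=T^{o(1)}$. So Proposition \ref{prop:model1} gives
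\[
\prod_{k\in I_j}(Z_k/e_k)^{2\beta_k}\le1+\sum_{k\in I_j}(Z_k/e_k)^2\ll1+\sum_{k\in I_j}\Omega_1(t+\alpha_k)/e_k^2 .
\]
Multiplying over $j$ and using \eqref{eq:poly}, we obtain
\[
\prod_{k\le m}Z_k^{2\beta_k}\ll\sum_{S,v,l}|\cN_{S,v,l}(t)|^4\prod_{k\in S}\Omega_1(t+\alpha_k),
\]
where $v$ and $l$ now run over all their values. Integrate, and apply Lemma \ref{lem:diag} and Proposition \ref{prop:torus}. The integral is
\begin{equation}\label{eq:final}
\ll T\sum_{v\le J+1}\big(e^{-K_v}\fS+N^{-1}(\log T)^{O(1)}\big)\ll T\fS .
\end{equation}

\emph{Case} (a). If $r=1$, take $\mathcal E=\emptyset$. Otherwise let $\mathcal E$ consist of the vectors $(\theta_1,\dots,\theta_r)$ that either have a subvector in the exceptional set of Proposition \ref{prop:transfer}, or satisfy
\begin{equation}\label{eq:markov}
\int_T^{2T}\prod_{j\le r}\big(1+Z(t+\theta_j)^4\big)\,dt>TN^{2-\beta_0}.
\end{equation}
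The left side of \eqref{eq:markov} has mean $\ll T(\log T)^{4r}$. So Markov's inequality and Proposition \ref{prop:transfer} give $\meas\mathcal E\ll T^{r-c(2-\beta_0)}$ with $c=\kappa/20$.

Put $Y_j=\max(1,\max_{k\in I_j}Z_k)$. Where $Y_2\cdots Y_r>N$, which requires $r\ge2$, we have
\[
\prod_{k\le m}Z_k^{2\beta_k}\le Y_1^4(Y_2\cdots Y_r)^{2\beta_0}\le N^{-2(2-\beta_0)}\sum_{k_1\in I_1,\dots,k_r\in I_r}\ \prod_{j\le r}(1+Z_{k_j}^4).
\]
No transversal satisfies \eqref{eq:markov}, so these $t$ contribute $O(T)$.

For the remaining $t$ we use $\beta(I_j)\le2$, which gives
\[
\prod_{k\in I_j}(Z_k/e_k)^{2\beta_k}\le1+\sum_{k\in I_j}(Z_k/e_k)^4 .
\]
Multiplying over $j$, and using \eqref{eq:poly} for both $S$ and the empty set, we obtain
\[
\prod_{k\le m}Z_k^{2\beta_k}\ll\sum_{S,v,l}|\cN_{S,v,l}(t)\,\cN_{\emptyset,v,l}(t)|^2\prod_{k\in S}Z_k^4 .
\]
Since $Y_2\cdots Y_r\le N$, each such $t$ lies in the set $\mathcal T$ attached to $(\alpha_k)_{k\in S}$. Propositions \ref{prop:transfer} and \ref{prop:torus} therefore bound the integral over these $t$ by \eqref{eq:final}.

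In both cases $M_{\ba,\bb}(T)\ll T\fS$, which is \eqref{eq:main}. This proves Theorem \ref{thm:cluster}, and with it Theorem \ref{thm:main}.
\end{proof}

\end{document}
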